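# Discrete ϑ-conformal maps, complex earthquakes and a disc of uniformization theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Discrete $\vartheta$-conformal maps join the two standard notions of discrete conformality by a real parameter. We show that this parameter runs along the boundary of a disc whose centre is classical conformal equivalence, and that a uniformization theorem holds at every point inside the disc. For polyhedral surfaces this extends Troyanov's theorem. Our main result concerns convex cocompact hyperbolic 3-manifolds. We apply to the boundary of the convex core the complex earthquake along $z$ times its bending lamination. For $\operatorname{Im}z>0$ the resulting Riemann surface determines the manifold, and every Riemann surface occurs. For real $z$ it still determines the manifold, and a surface occurs exactly if all its meridians are longer than $2\pi|z|$. The Ahlfors–Bers theorem is the case $z=i$, and Thurston's induced metric conjecture, recently proved by Dular and Schlenker, is the case $z=0$.

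## 1. Introduction

A uniformization theorem says that a conformal structure singles out exactly one geometric object. By Troyanov's theorem [Tr], a Riemann surface with marked points carries a flat metric with prescribed cone angles, unique up to scale. By the Ahlfors–Bers theorem (see [MT]), a conformal structure on the boundary of a suitable 3-manifold belongs to a unique convex cocompact hyperbolic metric.

Discrete conformal geometry offers two substitutes for the conformal structure. Circle patterns use the intersection angles of circumcircles [Ri, BS1], and discrete conformal equivalence uses length cross-ratios [Luo, GLSW]. These are the bending angles and the induced metric of one convex pleated surface [BPS].

The boundary of the convex core of a hyperbolic 3-manifold is also a convex pleated surface. Thurston conjectured that its bending lamination determines the manifold, and that its induced metric does too. Bonahon and Otal [BO] and Lecuire [Le] characterized the bending laminations. Dular and Schlenker proved the first conjecture in 2024 [DS1] and the second in December 2026 [DS2].

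Bücking [Bü] connected the two discrete theories by a family of notions with a parameter $\vartheta$. She proved local rigidity and asked how the family is related to hyperbolic polyhedra. In this article we start from the observation that her invariant is the *earthquake of the induced metric along $\tan\vartheta$ times the bending lamination*. We then replace $\tan\vartheta$ by a number $z$ in the closed upper half-plane, using McMullen's complex earthquakes [Mc]. The classical conformal structure becomes a member of the same family.

| parameter | polyhedral surface | hyperbolic 3-manifold |
|---|---|---|
| $z=i$ | conformal structure | conformal boundary |
| $z=0$ | length cross-ratios | metric on the convex core boundary |
| $z=\tan\vartheta$ | $\vartheta$-conformal invariant | earthquake of this metric |
| $z\to\infty$ | intersection angles | bending lamination |

Our main result, Theorem 4.1, is existence and uniqueness for convex cocompact manifolds at every finite $z$ with $\operatorname{Im}z\ge0$. The parameter may be chosen independently on each boundary component. For real $z$ there is exactly one obstruction to existence: every meridian must be longer than $2\pi|z|$. One consequence is that the conformal structure of the surface at any fixed distance from the convex core determines the manifold and can be prescribed freely. Theorem 3.1 is the corresponding result for polyhedral surfaces of any genus and with any cone angles, for $\operatorname{Im}z>0$.

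Both proofs compare two signs. A certain signed area is non-positive for deformations of the geometric object and positive for deformations which fix the conformal structure. Changing the parameter from $i$ to $z$ multiplies this area by $\operatorname{Im}z$. This gives local invertibility, and the Schwarz lemma in $z$ gives properness. The obstruction for real $z$ comes from a triangle inequality for twisted lengths, see Section 5.

Several ingredients are due to others. The complex linearity of infinitesimal grafting was found by Bonahon [Bo1, Bo2] and exploited by Dumas and Wolf [DW]. Epstein, Marden and Markovic [EMM] used complex earthquakes to compare a domain with its convex hull. Lemma 3.2 is a form of Rivin's concavity of volume [Ri], see also [DE]. Li and Xiang [LX] use a comparison of signs, and an integration over triangles and strips like that in Lemma 3.3, for circle packings on projective surfaces. For real parameters we rely on the infinitesimal rigidity theorem of [DS2], so we give no new proof of the case $z=0$. For non-real parameters we do not need [DS2].

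## 2. Definitions and basic properties

Let $\mathbb H$ be the open upper half-plane. Let $\Sigma$ be a closed connected oriented surface and $V\subset\Sigma$ a finite non-empty set with $\chi(\Sigma\setminus V)<0$. Denote the Teichmüller space of $\Sigma\setminus V$ by $\mathcal T(\Sigma,V)$.

Fix angles $\Theta_v>0$ with $\sum_v(2\pi-\Theta_v)=2\pi\chi(\Sigma)$. Let $\mathcal E(\Theta)$ be the space of flat metrics with these cone angles, up to isotopy and scale. In edge length coordinates it is a smooth manifold of the same dimension as $\mathcal T(\Sigma,V)$. Indeed, the derivative of the cone angles under vertex scaling is the cotan-Laplacian, which has corank one. By [Tr], taking the conformal structure is a bijection $\mathcal E(\Theta)\to\mathcal T(\Sigma,V)$.

Consider a geodesic triangulation with vertex set $V$ and edge set $E$. Loops and multiple edges are allowed, and sums over the edges at a vertex count loops twice. For an edge $e=[v_i,v_j]$, develop its left triangle $\Delta[v_i,v_j,v_k]$ and its right triangle $\Delta[v_i,v_l,v_j]$ into $\mathbb C$. Let $\alpha_k,\alpha_l$ be the angles opposite $e$. With $W(w)=(w-v_i)/(v_j-w)$, the cross-ratio of $e$ is $Q_e=W(v_l)/W(v_k)$, with argument $\alpha_k+\alpha_l$. We define the *complex shear*
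$$\sigma_e=i\pi-\log Q_e=s_e+i\beta_e,\qquad s_e=-\log|Q_e|,\quad \beta_e=\pi-\alpha_k-\alpha_l. \tag{2.1}$$
Summing around a vertex gives $\sum_{e\text{ at }v}\sigma_e=i\Theta_v$.

A map is discrete $\vartheta$-conformal [Bü] if it preserves all numbers $\operatorname{Re}[e^{-i\vartheta}\log Q_e]$. For $\vartheta\neq\pi/2$ and $t=\tan\vartheta$ we have
$$s_e+t\beta_e=\pi t-\operatorname{Re}[e^{-i\vartheta}\log Q_e]/\cos\vartheta. \tag{2.2}$$
So the preserved object is the hyperbolic surface with shear coordinates $s+t\beta$. We extend it to complex $t$.

**Definition 2.1.** Call $\sigma\in\mathbb C^E$ *admissible* if $\operatorname{Im}\sigma_e\ge0$ for all $e$ and all sums $\kappa_v=\sum_{e\text{ at }v}\sigma_e$ lie in $\mathbb H$. Take an ideal hyperbolic triangle for each face. The *midpoint* of a side is the foot of the perpendicular from the opposite vertex. For each edge $e=[v_i,v_j]$ take the strip
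$$B_e=\{\xi\in\mathbb C:\ 0\le\operatorname{Im}\xi\le\operatorname{Im}\sigma_e\},$$
with $\operatorname{Re}\xi$ increasing towards $v_j$. Glue the right triangle by arclength to the lower side, with its midpoint at $0$. Glue the left triangle to the upper side, with its midpoint at $\sigma_e$. Denote the resulting surface by $Y(\sigma)$.

In the coordinate $e^\xi$ the right triangle is the circular triangle with vertices $0,\infty,-i$. In the coordinate $e^{\xi-\sigma_e}$ the left triangle has vertices $0,\infty,i$. These charts give $Y(\sigma)$ a complex projective structure, and hence a complex structure. A *standard chart* of a triangle is a projective chart which places its vertices at three points independent of $\sigma$.

**Lemma 2.2.** *The ends of $Y(\sigma)$ are punctures, and $Y$ extends to a holomorphic map into $\mathcal T(\Sigma,V)$ near every admissible $\sigma$.*

*Suppose that $c\in\mathbb C^E$ has sum zero at every vertex and that $dY_\sigma(c)=0$. Then each triangle $T$ carries a holomorphic vector field $F_T$, which continues analytically to the universal cover, such that:*

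*(i) on $B_e$ we have $F_{\rm right}-F_{\rm left}=c_e\,\partial_\xi$;*

*(ii) if a standard chart $w$ places a corner of $T$ at $\infty$, then $F_T=(\eta w+O(|w|^{1-\delta}))\,\partial_w$ at this corner, for some $\eta\in\mathbb C$ and $\delta>0$, uniformly for bounded $\arg w$.*

*Proof.* Take a standard chart $w$ with the vertex $v$ at $\infty$. Near $v$ the triangles are Euclidean half-strips, and the $B_e$ are sectors of angle $\operatorname{Im}\sigma_e$. One turn around $v$ has holonomy $w\mapsto e^{\kappa}w+b$ and increases $\log w$ by $\kappa+o(1)$. Here $\kappa=\kappa_v$, and $b$ is an entire function of $\sigma$.

Let $\kappa^0$ be the value of $\kappa$ at a given admissible point. For $\kappa$ near $\kappa^0$ put
$$\psi(\zeta)=\frac1{1-e^\kappa}\quad\text{if } e^{\kappa^0}\ne1,\qquad \psi(\zeta)=\frac{e^{(1-\kappa^0/\kappa)\zeta}-1}{e^\kappa-1}\quad\text{if } e^{\kappa^0}=1 .$$
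In both cases $\psi$ is holomorphic in $(\kappa,\zeta)$ and satisfies $\psi(\zeta+\kappa)=e^\kappa\psi(\zeta)+1$. It is $O(e^{\operatorname{Re}\zeta/2})$ as $\operatorname{Re}\zeta\to+\infty$ in a horizontal strip. Therefore
$$w=e^\zeta+b\,\psi(\zeta) \tag{2.3}$$
defines a coordinate $\zeta=\log w+o(1)$ in which one turn around $v$ is $\zeta\mapsto\zeta+\kappa$. Since $\operatorname{Im}\kappa>0$, the function $u=\exp(-2\pi i\zeta/\kappa)$ maps a neighbourhood of the end conformally onto a punctured disc.

Cover the rest of the surface by finitely many small discs in standard charts. Their transition maps are compositions of constant Möbius maps and multiplications by $e^{\pm\sigma_e}$. The transitions to the $u$-discs are given by (2.3). All these maps are holomorphic in $\sigma$, whether $\sigma$ is admissible or not. After shrinking the discs slightly, we may glue them with the transition maps of any nearby $\sigma$. This gives a holomorphic family of closed Riemann surfaces with marked points, whose fibre at admissible $\sigma$ is $Y(\sigma)$. The first claim follows.

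If $dY_\sigma(c)=0$, this family has a first-order holomorphic trivialization in the direction $c$ which preserves the marked points. Let $F_T=\dot w\,\partial_w$ be the variation of a standard chart of $T$ in this trivialization. It does not depend on the choice of standard chart. The charts $e^\xi$ and $e^{\xi-\sigma_e}$ give $\dot\xi\,\partial_\xi$ and $(\dot\xi-c_e)\,\partial_\xi$, which proves (i).

At a vertex we have $\dot\kappa=0$, and $\dot u$ is holomorphic and vanishes at $u=0$. Thus $\dot\zeta=\eta+O(u)$. Differentiating (2.3) gives (ii). ∎

Every metric in $\mathcal E(\Theta)$ has a Delaunay triangulation, that is, one with $\beta\ge0$. It is unique up to flips of edges with $\beta_e=0$, see [BS2].

**Definition 2.3.** For $z\in\mathbb H$ the *$z$-conformal structure* of $d\in\mathcal E(\Theta)$ is $\Phi_z(d)=Y(s+z\beta)$, where $s$ and $\beta$ belong to a Delaunay triangulation of $d$.

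Note that $s+z\beta$ is admissible, because $\kappa_v=z\Theta_v$.

**Lemma 2.4.** *The map $\Phi_z:\mathcal E(\Theta)\to\mathcal T(\Sigma,V)$ is well defined and $C^1$, with derivative $dY(\dot s+z\dot\beta)$. Moreover, $\Phi_i(d)$ is the conformal structure of $d$.*

*Proof.* Flipping $e$ changes the complex shears by a map $G$. It replaces $\sigma_e$ by $-\sigma_e$ and adds integer multiples of $\log(1+e^{\pm\sigma_e})$ to the neighbouring shears.

If $\sigma_e$ is real, the flip only retriangulates an ideal quadrilateral in $Y(\sigma)$. So $Y'\circ G=Y$ at such points, where $Y'$ belongs to the new triangulation. These points include a slice $\operatorname{Im}\sigma=\text{const}$, so the identity also holds for the holomorphic extensions.

If $\beta_e=0$, then $G(s+z\beta)=G(s)+z\beta$, and $dG$ at $s+z\beta$ is a real matrix independent of $z$. Hence the smooth maps $Y(s+z\beta)$ given by the different Delaunay triangulations of $d$ have the same value and derivative at $d$. Every metric near $d$ has one of these finitely many triangulations as a Delaunay triangulation. Thus $\Phi_z$ is well defined and $C^1$.

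The maximal round discs immersed in $\Sigma\setminus V$ are the empty discs centred on Voronoi vertices and Voronoi edges. In each disc take the hyperbolic convex hull of the vertices on its boundary. These hulls partition $\Sigma\setminus V$, see [KP]. The Voronoi vertices give the ideal polygons of $Y(s+i\beta)$. The Voronoi edge dual to $e$ gives a horizontal strip in the coordinate $\log W$. The midpoints of the adjacent triangles lie at $\log W(v_l)+i\pi/2$ and $\log W(v_k)-i\pi/2$, and these differ by $\sigma_e$. So $Y(s+i\beta)$ is the flat surface with its vertices removed. ∎

By Royden's theorem [Ro], every holomorphic map $f$ from $\mathbb H$ to a Teichmüller space satisfies
$$d_{\rm Teich}(f(z),f(i))\le d_{\mathbb H}(z,i). \tag{2.4}$$
Recall also that Teichmüller space is a cell and that its closed balls are compact.

## 3. A uniformization theorem for polyhedral surfaces

The aim of this section is the following theorem, which will follow from Lemmas 3.2 and 3.3.

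**Theorem 3.1.** *For every $z\in\mathbb H$ the map $\Phi_z:\mathcal E(\Theta)\to\mathcal T(\Sigma,V)$ is a $C^1$ diffeomorphism. In particular, every $z$-conformal class contains a flat metric with cone angles $\Theta$, unique up to scale.*

### 3.1. The area of a deformation

Let $c\in\mathbb C^E$ have sum zero at every vertex. Then we can assign numbers $\eta$ to the corners of the triangles so that $\eta$ increases by $c_e$ whenever we cross $e$ counterclockwise around a vertex. The numbers $\eta_0,\dots,\eta_r=\eta_0$ at one vertex form a closed polygon. Let $A(c)$ be twice the total signed area of these polygons:
$$A(c)=\sum_v\sum_{n}\operatorname{Im}(\bar\eta_{n}\,c_{e_n})=\sum_v\sum_n(\operatorname{Re}\eta_{n-1}+\operatorname{Re}\eta_n)\operatorname{Im}c_{e_n},\qquad c_{e_n}=\eta_n-\eta_{n-1}.$$
In the first sum $\eta_n$ may be replaced by $\eta_{n-1}$. The real linear map $x+iy\mapsto x+zy$ has determinant $\operatorname{Im}z$, so
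$$A(\dot s+z\dot\beta)=\operatorname{Im}z\cdot A(\dot s+i\dot\beta). \tag{3.1}$$

**Lemma 3.2.** *Every non-zero tangent vector of $\mathcal E(\Theta)$ satisfies $A(\dot s+i\dot\beta)<0$.*

*Proof.* Let $x_e$ be the variation of the logarithm of the length of $e$. By (2.1), $\dot s_{ij}=x_{ik}-x_{jk}+x_{jl}-x_{il}$. So at the corner $v_i$ of $\Delta[v_i,v_j,v_k]$ we may take $\operatorname{Re}\eta=x_{ij}+x_{ik}-x_{jk}$. The four corners next to $e$ then add up to $4x_e$. Hence
$$A=4\sum_ex_e\dot\beta_e=-4\sum_T\sum_{n=1}^3x_n\dot\alpha_n=-4\sum_T\sum_{n=1}^3\cot\alpha_n\;\dot\alpha_n^2 .$$
Here $\alpha_n$ is the angle of $T$ opposite its $n$-th side, and the last step uses the law of sines and $\sum_n\dot\alpha_n=0$. The form $\sum_n\cot\alpha_n\,\dot\alpha_n^2$ is positive definite on the plane $\sum_n\dot\alpha_n=0$. If all $\dot\alpha_n$ vanish, the deformation is a scaling. ∎

### 3.2. Deformations which fix the conformal structure

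**Lemma 3.3.** *Let $\sigma$ be admissible. If $c\ne0$ has sum zero at every vertex and $dY_\sigma(c)=0$, then $A(c)>0$.*

*Proof.* Take the fields of Lemma 2.2. On $B_e$ write $F_{\rm right}=f\,\partial_\xi$, so that $F_{\rm left}=(f-c_e)\,\partial_\xi$. By (ii), the derivatives of $f$ decay exponentially at both ends. Also $f(+\infty)$ and $-f(-\infty)$ are the numbers $\eta$ of (ii) for the corners of the right triangle at $v_j$ and $v_i$. By (i), these numbers increase by $c_e$ counterclockwise around either endpoint. Therefore
$$A(c)=\sum_e\operatorname{Im}\Big(\overline{\big(f(+\infty)-f(-\infty)\big)}\;c_e\Big). \tag{3.2}$$

*Triangles.* Realize $T$ in the upper half-plane and write $F=F_T$. Let
$$P_w(x)=F(w)+F'(w)(x-w)+\tfrac12F''(w)(x-w)^2$$
be the Möbius vector field which osculates $F$ at $w$. The 1-form
$$\nu=F'''(w)\,\overline{P_w(\bar w)}\;dw$$
is the product of a quadratic differential and a vector field, so it does not depend on the half-plane coordinate. From $\partial_wP_w(x)=\frac12F'''(w)(x-w)^2$ we get $\operatorname{Im}d\nu=-4(\operatorname{Im}w)^2|F'''|^2\,d\mathrm{Area}$. At a corner placed at $\infty$, (ii) gives $\nu=O(|w|^{-1-\delta})\,dw$. So Stokes' theorem yields
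$$\operatorname{Im}\int_{\partial T}\nu=-4\int_T(\operatorname{Im}w)^2|F_T'''|^2. \tag{3.3}$$

*Sides.* On the lower side of $B_e$ use $w=ie^\xi$, so that $\bar w=-w$. Then $F=wf$, $F'''=(f'''-f')/w^2$ and $P_w(\bar w)=w(2f''-f)$. Thus
$$\nu=(f'''-f')(\bar f-2\bar f'')\,d\xi .$$
On the upper side the same formula holds with $f-c_e$ in place of $f$.

*Strips.* Let $I_e(y)$ be the imaginary part of the integral of $(f'''-f')(\bar f-2\bar f'')$ over the line $\operatorname{Im}\xi=y$. Integration by parts gives
$$I_e(y)=-\operatorname{Im}\int\big(f'\bar f+3f''\bar f'+2f'''\bar f''\big)\,dx .$$
For $g=f,f',f''$ the Cauchy–Riemann equations give
$$\frac d{dy}\operatorname{Im}\int g'\bar g\,dx=\operatorname{Re}\int\big(g''\bar g-|g'|^2\big)\,dx=-2\int|g'|^2\,dx .$$
Hence $I_e'(y)=2\int(|f'|^2+3|f''|^2+2|f'''|^2)\,dx$.

Now sum (3.3) over all triangles. The right triangle of $e$ contributes $-I_e(0)$. The left triangle contributes
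$$I_e(\operatorname{Im}\sigma_e)+\operatorname{Im}\big(\bar c_e\,(f(+\infty)-f(-\infty))\big).$$
By (3.2) the last terms add up to $-A(c)$. We obtain
$$A(c)=4\sum_T\int_T(\operatorname{Im}w)^2|F_T'''|^2+2\sum_e\int_{B_e}\big(|f'|^2+3|f''|^2+2|f'''|^2\big).$$
If this vanishes, each $F_T$ is a Möbius field. By (ii) it vanishes at the three vertices of $T$, so $F_T=0$. Then $c=0$ by (i). ∎

*Proof of Theorem 3.1.* For a non-zero tangent vector, Lemma 3.2 and (3.1) give $A(\dot s+z\dot\beta)<0$. By Lemmas 2.4 and 3.3 this vector is not in the kernel of $d\Phi_z$. So $\Phi_z$ is a local diffeomorphism.

The map $\Phi_i$ is bijective by Troyanov's theorem, hence a diffeomorphism. By (2.4), $\Phi_z$ stays at bounded distance from $\Phi_i$, so it is proper. It is therefore a covering of a cell by a connected manifold, and thus a diffeomorphism. ∎

## 4. A uniformization theorem for convex cores

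Let $M$ be a compact oriented 3-manifold whose interior admits a convex cocompact hyperbolic metric. Assume that its boundary $S=S_1\sqcup\dots\sqcup S_k$ is non-empty and that each $S_j$ has genus at least two. Let $\mathcal{CC}$ be the space of these metrics up to isotopy. A point of $\mathcal{CC}$ is *Fuchsian* if its limit set lies in a circle. A *meridian* is an essential simple closed curve on $S$ which is null-homotopic in $M$.

Write $\mathcal T$, $\mathcal{ML}$ and $\mathcal P$ for the Teichmüller space, the space of measured laminations and the space of complex projective structures of $S$. Each is a product over the components. For $\lambda\in\mathcal{ML}$ let $E_{t\lambda}:\mathcal T\to\mathcal T$ be the earthquake flow and $\operatorname{Gr}_\lambda:\mathcal T\to\mathcal P$ the grafting map. Let $\operatorname{gr}_\lambda m\in\mathcal T$ be the Riemann surface underlying $\operatorname{Gr}_\lambda m$. The *complex earthquake* is
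$$\operatorname{eq}_{z\lambda}=\operatorname{gr}_{y\lambda}\circ E_{t\lambda},\qquad z=t+iy,\quad y\ge0 .$$
We choose the direction of earthquakes so that it is holomorphic in $z$, see [Mc]. A tuple $z=(z_1,\dots,z_k)$ acts componentwise.

For $\rho\in\mathcal{CC}$ let $m$ be the induced metric and $\lambda$ the bending lamination of the boundary of the convex core. In the Fuchsian case this boundary consists of both sides of the core, and $\lambda$ is zero or a multicurve with weights $\pi$. In analogy with Definition 2.3 we put
$$\Phi_z(\rho)=\operatorname{eq}_{z\lambda}(m).$$

**Theorem 4.1.** *Let $z_1,\dots,z_k\in\mathbb H\cup\mathbb R$. Then $\Phi_z$ is a homeomorphism from $\mathcal{CC}$ onto*
$$U_z=\big\{X\in\mathcal T:\ \ell_X(\gamma)>2\pi|z_j|\text{ for all } j\text{ with }z_j\in\mathbb R\text{ and all meridians }\gamma\subset S_j\big\}.$$
*It is $C^1$, and its derivative is invertible at every non-Fuchsian point. If no $z_j$ is real, it is a $C^1$ diffeomorphism onto $\mathcal T$.*

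If the boundary is incompressible, for example for quasi-Fuchsian manifolds, then $U_z=\mathcal T$ for all $z$. In this section we prove the last two sentences of the theorem. The first is completed in Section 5.

### 4.1. Brief review of known results

Let $\omega$ be the Weil–Petersson form and $J$ the complex structure of $\mathcal T$, with $\omega(b,Jb)>0$ for $b\ne0$. We use the following facts.

**(R1)** The map $(m,\lambda)\mapsto\operatorname{Gr}_\lambda m$ is a homeomorphism $\mathcal T\times\mathcal{ML}\to\mathcal P$ (Thurston, see [Du]). The projection $p:\operatorname{Gr}_\lambda m\mapsto m$ is $C^1$ [Bo2, Theorem 3]. For every smooth path $\operatorname{Gr}_{\lambda_r}m_r$ in $\mathcal P$ starting at $\operatorname{Gr}_\lambda m$ there is a vector $b\in T_m\mathcal T$ such that
$$\frac d{dr}\Big|_{0^+}\operatorname{Gr}_{y\lambda_r}m_r=d\operatorname{Gr}_{y\lambda}(\dot m)+iy\;d\operatorname{Gr}_{y\lambda}(b)\qquad\text{for all }y>0. \tag{4.1}$$
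Here $b$ is the shear along the transverse cocycle $\dot\lambda$. This is [Bo2, Proposition 5] together with the holomorphy of shear-bend coordinates [Bo1], compare [DW, Section 3].

**(R2)** Up to a constant factor in time, $E_{t\lambda}$ is the Hamiltonian flow of the length of $\lambda$. It preserves $\omega$ and this length, and it depends continuously on $(t,\lambda)$ in the $C^1$ topology. Moreover, $\ell_{E_{t\lambda}m}(\gamma)\le\ell_m(\gamma)+|t|\,i(\lambda,\gamma)$. See [Ke1, Ke2, Wo].

**(R3)** Each $\operatorname{gr}_\lambda$ is a real-analytic diffeomorphism of $\mathcal T$ [SW].

**(R4)** Goldman's form $\Omega$ is a holomorphic symplectic form on $\mathcal P$. We scale it so that it restricts to $\omega$ on the Fuchsian structures [Go]. The fibres of $\mathcal P\to\mathcal T$ are Lagrangian [Ka]. The projective structure at infinity of $\rho$ is $\operatorname{Gr}_\lambda m$, and this embeds $\mathcal{CC}$ as a complex Lagrangian submanifold of $\mathcal P$, see [Du, Lo]. By the Ahlfors–Bers theorem, $\Phi_{(i,\dots,i)}$ is a homeomorphism onto $\mathcal T$.

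**(R5)** The map $\rho\mapsto\lambda$ is a homeomorphism from the open dense set of non-Fuchsian points onto an open subset of $\mathcal{ML}$ [DS1]. Hence the non-Fuchsian points whose bending locus is a pants decomposition are dense in $\mathcal{CC}$.

**(R6)** The non-Fuchsian points bent along a given pants decomposition form a smooth submanifold, with the bending angles $\theta_n$ as coordinates [BO]. If $\ell_n$ are the lengths of the pants curves, the matrix $(\partial\ell_n/\partial\theta_{n'})$ is symmetric and negative definite [CS]. (In [CS] the variables are the cone angles $2\pi-2\theta_n$.)

**(R7)** The derivative of $\rho\mapsto m$ is invertible at non-Fuchsian points [DS2, Theorem 1.2].

We also need the sign in Wolpert's formula [Wo] for Fenchel–Nielsen coordinates. With twists measured in the direction of $E$,
$$\omega=c_0\sum_n d\ell_n\wedge d\tau_n,\qquad c_0>0. \tag{4.2}$$
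Indeed, $J\partial_{\tau_n}$ is infinitesimal grafting along the $n$-th curve, which does not increase $\ell_n$. So $0<\omega(\partial_{\tau_n},J\partial_{\tau_n})=-c_0\,d\ell_n(J\partial_{\tau_n})$ forces $c_0>0$.

### 4.2. The derivative of a complex earthquake

**Lemma 4.2.** *Every tangent vector $v$ of $\mathcal P$ at $\operatorname{Gr}_\lambda m$ has a unique decomposition*
$$v=d\operatorname{Gr}_\lambda(a)+i\,d\operatorname{Gr}_\lambda(b),\qquad a,b\in T_m\mathcal T .$$
*The components $(a,b)$ depend continuously on $v\in T\mathcal P$, and $d\operatorname{Gr}_\lambda$ depends continuously on $(m,\lambda)$. If $v,v'$ are tangent to a common Lagrangian submanifold, then*
$$\omega(a,a')=\omega(b,b'),\qquad\omega(a,b')=\omega(a',b). \tag{4.3}$$

*Proof.* By (4.1) with $y=1$, the linear map $(a,b)\mapsto v$ is onto. It is therefore bijective, and $a=dp(v)$. The vector $-iv$ has components $(b,-a)$, so $b=dp(-iv)$. Both continuity statements follow because $p$ is $C^1$.

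If $\lambda$ is supported on a pants decomposition, grafting adds $i\theta_n$ to the twist parameters of the holonomy. Formula (4.2) continues analytically to $\Omega$ in complex Fenchel–Nielsen parameters, so $\operatorname{Gr}_\lambda^*\Omega=\omega$. By continuity this holds for all $\lambda$. Thus $\Omega(v,v')=\omega(a+ib,a'+ib')$, where $\omega$ is extended complex bilinearly. Taking real and imaginary parts gives (4.3). ∎

**Lemma 4.3.** *For $\operatorname{Im}z\ge0$ the map $\pi_z:\mathcal P\to\mathcal T$, $\operatorname{Gr}_\lambda m\mapsto\operatorname{eq}_{z\lambda}m$, is $C^1$, and*
$$d\pi_z(v)=d\operatorname{eq}_{z\lambda}(a)+z\;d\operatorname{eq}_{z\lambda}(b). \tag{4.4}$$

*Proof.* It suffices to treat one component of $S$. Embed $\mathcal T$ holomorphically as a domain in a complex vector space. Let $D(z,v)$ be the right side of (4.4). It is jointly continuous by Lemma 4.2 and (R2). It is holomorphic in $z\in\mathbb H$, because $d\operatorname{eq}_{z\lambda}$ is a locally uniform limit of difference quotients which are holomorphic in $z$.

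For a smooth path $Z_r$ in $\mathcal P$ consider the identity
$$\pi_z(Z_1)-\pi_z(Z_0)=\int_0^1D(z,\dot Z_r)\,dr .$$
It holds for $z=iy$ with $y>0$, since by (4.1) the continuous integrand is the right derivative of $\pi_z(Z_r)$. Both sides are holomorphic on $\mathbb H$ and continuous up to $\mathbb R$. So it holds for all $z$, which proves the lemma. ∎

### 4.3. Comparison of signs

The number $\omega(a,b)$ now plays the role of the area $A$.

**Lemma 4.4.** *If $d\operatorname{gr}_\lambda(a)+J\,d\operatorname{gr}_\lambda(b)=0$ and $(a,b)\ne0$, then $\omega(a,b)>0$.*

*Proof.* By (R3) we can define $J_\lambda=(d\operatorname{gr}_\lambda)^{-1}J\,d\operatorname{gr}_\lambda$ on $T_m\mathcal T$. The hypothesis says that $a=-J_\lambda b$. Such pairs are the components of the vectors tangent to a fibre of $\mathcal P\to\mathcal T$. By (4.3) the form
$$(b,b')\mapsto\omega(-J_\lambda b,b')=\omega(b',J_\lambda b)$$
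is symmetric. It is also non-degenerate and continuous in $\lambda$. It is positive definite for $\lambda=0$, and hence for all $\lambda$. ∎

**Lemma 4.5.** *Every tangent vector $v$ of $\mathcal{CC}$ satisfies $\omega(a,b)\le0$. At non-Fuchsian points equality holds only for $v=0$.*

*Proof.* Put $g(v,v')=-\omega(a,b')$. The vector $iv$ has components $(-b,a)$. So by (4.3) the form $g$ is symmetric on $T_\rho\mathcal{CC}$, and
$$g(iv,iv')=g(v,v'),\qquad g(v,iv')=-\omega(a,a')=-\omega(b,b'). \tag{4.5}$$

First let $\rho$ be non-Fuchsian and bent along a pants decomposition. Let $R$ be the tangent space of the submanifold in (R6). For $v\in R$ we have $b=\sum_n\dot\theta_n\partial_{\tau_n}$. So by (4.2) and (R6),
$$g(v,v)=-c_0\sum_n\dot\ell_n\dot\theta_n>0\qquad\text{for }0\ne v\in R .$$
For $v,v'\in R$ both $b$ and $b'$ are twists, so $g(v,iv')=0$. Hence $g(v+iv',v+iv')=g(v,v)+g(v',v')$. Since $R$ has half the dimension of $\mathcal{CC}$, it follows that $R\oplus iR=T_\rho\mathcal{CC}$ and that $g$ is positive definite. By (R5) and continuity, $g\ge0$ everywhere.

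Suppose now that $g(v,v)=0$. Then $g(v,iv')=0$ for all $v'$, that is, $\omega(a,a')=0$. At a non-Fuchsian point $v'\mapsto a'$ is bijective by (R7). Thus $a=0$ and $v=0$. ∎

*Proof of the last two sentences of Theorem 4.1.* The map $\Phi_z$ is the restriction of $\pi_z$, so it is $C^1$. Suppose that $d\Phi_z(v)=0$. Write $(a_j,b_j)$ for the components of $v$ on $S_j$, and $z_j=t_j+iy_j$. On $S_j$ put
$$a'=dE_{t_j\lambda}(a_j+t_jb_j),\qquad b'=y_j\,dE_{t_j\lambda}(b_j).$$
Then (4.4) reads $d\operatorname{gr}_{y_j\lambda}(a')+J\,d\operatorname{gr}_{y_j\lambda}(b')=0$. By (R2), $\omega(a',b')=y_j\,\omega(a_j,b_j)$.

If $y_j>0$, Lemma 4.4 gives $\omega(a_j,b_j)>0$ unless $a_j=b_j=0$. If $y_j=0$, then $a_j=-t_jb_j$, so $\omega(a_j,b_j)=0$. By Lemma 4.5 the sum over $j$ is at most zero, so every term vanishes. Hence $v=0$ if no $z_j$ is real. By the equality case of Lemma 4.5, also $v=0$ if $\rho$ is not Fuchsian.

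If no $z_j$ is real, $\Phi_z$ is thus a local diffeomorphism. By (2.4) it stays at bounded distance from the Ahlfors–Bers homeomorphism. So it is proper, hence a covering, hence a diffeomorphism. ∎

**Corollary 4.6.** *For every $r>0$, the conformal structure of the boundary of the $r$-neighbourhood of the convex core defines a $C^1$ diffeomorphism $\mathcal{CC}\to\mathcal T$.*

*Proof.* Passing to this surface stretches $m$ by $\cosh r$ and the bending measure by $\sinh r$. Its conformal structure is therefore $\operatorname{gr}_{(\tanh r)\lambda}m$, see [BB]. Take all $z_j=i\tanh r$. ∎

## 5. Real parameters and twisted trigonometry

It remains to prove that $\Phi_z$ is injective with image $U_z$ when some $z_j$ are real.

### 5.1. A triangle inequality and the length of meridians

Fix $t\in\mathbb R$. For a non-zero complex number $w$ with a chosen argument $\varphi\in\mathbb R$ define its *twisted length*
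$$N(w)=|w|\,e^{t\varphi}.$$
On a half-plane with a continuous choice of argument, $N$ is positively homogeneous of degree one. It is convex there because $(e^{t\varphi})''+e^{t\varphi}>0$. Hence, within such a half-plane,
$$N(w+w')\le N(w)+N(w'). \tag{5.1}$$

**Lemma 5.1.** *For every $\rho\in\mathcal{CC}$, every meridian $\gamma$ and every $t\in\mathbb R$ we have $\ell_{E_{t\lambda}m}(\gamma)\ge2\pi|t|$.*

*Proof.* By (R5) and continuity we may assume that $\rho$ is not Fuchsian and that $\lambda$ is a multicurve. The $m$-geodesic $\gamma$ lifts to a simple closed curve $\tilde\gamma$ on the boundary of the convex hull of the limit set $\Lambda$. This curve crosses bending lines a finite, non-zero number of times. Consecutive lines span ideal quadrilaterals, which we cut along diagonals. We obtain a cyclic chain of ideal triangles along $\tilde\gamma$. We call the edges crossed by $\tilde\gamma$ its *rungs*.

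*Projection to the plane.* The boundary of the convex hull together with $\Lambda$ is a sphere, which $\tilde\gamma$ cuts into two discs. Each disc meets $\Lambda$, because $\gamma$ is essential. No non-empty open part of $\Lambda$ lies in finitely many circles. Otherwise an open part would lie in one circle by Baire's theorem, and then all of $\Lambda$ would by self-similarity. So in either disc we can choose a limit point on none of the circumcircles of the chain. Move this point to $\infty$ in the upper half-space model.

Vertical projection maps the chain to a chain of Euclidean triangles and $\tilde\gamma$ to a simple closed polygon. The inside of the polygon is the image of the disc which does not contain $\infty$. Hence the two choices of disc give the two orientations of the polygon.

Direct each rung so that the polygon crosses it from right to left. Its complex shear $\sigma=s+i\beta$ is given by (2.1). Here $s$ is the shear of $m$ and $\beta$ is the bending angle. The earthquake replaces $s$ by $s+t\beta$.

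*Arguments.* Suppose the polygon enters a triangle through the rung from $p$ to $q$, and let $o$ be the third vertex. Put
$$r=q-p,\qquad r_1=o-p,\qquad r_2=q-o,$$
so that $r=r_1+r_2$. Given $\arg r$, define $\arg r_1$ by adding the angle at $p$, and $\arg r_2$ by subtracting the angle at $q$. Then (5.1) applies to these three vectors. The next rung is $r_1$ or $r_2$, and we continue with its argument. The rungs are transverse to a simple closed polygon. By Hopf's theorem on turning tangents, their argument changes by $2\pi\varepsilon$ after one circuit, where $\varepsilon=\pm1$ is the orientation. We choose the disc so that $\varepsilon t=-|t|$.

*Holonomy.* If the next rung is $r_1$, put $(r_1^*,r_2^*)=(r,r_2)$ and $K=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. Otherwise put $(r_1^*,r_2^*)=(r_1,r)$ and $K=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. In both cases $K$ maps $(r_1,r_2)$ to $(r_1^*,r_2^*)$.

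Mark the data of the next triangle by primes. Let $\alpha$ and $\alpha'$ be the angles of the two triangles opposite their common rung. Then $\arg r_1^*-\arg r_2^*=\alpha$ and $\arg r_1'-\arg r_2'=\pi-\alpha'$. So for the chosen arguments (2.1) gives
$$\log(r_1'/r_2')=\sigma+\log(r_1^*/r_2^*). \tag{5.2}$$
The ratios $r_1/r_2$ and $r_1^*/r_2^*$ are the values at $\infty$ of two standard charts of the triangle. Thus $K$ and $D(\sigma)=\operatorname{diag}(e^{\sigma/2},e^{-\sigma/2})$ are the usual changes of chart along a chain of triangles. In particular, the holonomy of $\gamma$ in $E_{t\lambda}m$ is, up to inversion and conjugation, the ordered product $H$ of the matrices $D(s+t\beta)K$.

*Estimate.* Assign to each triangle the positive vectors
$$x=\frac{(N(r_1),N(r_2))}{\sqrt{N(r)N(r_1)N(r_2)}},\qquad x^*=\frac{(N(r_1^*),N(r_2^*))}{\sqrt{N(r)N(r_1)N(r_2)}} .$$
By (5.1), $x^*\le Kx$ in both entries. The entries of $x^*$ and those of $x'$ have the same product $1/N(r')$. By (5.2) their ratios differ by the factor $e^{s+t\beta}$. Hence
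$$x'=D(s+t\beta)\,x^*\le D(s+t\beta)K\,x .$$
After one circuit $x$ is multiplied by $e^{-\pi\varepsilon t}=e^{\pi|t|}$. All the matrices have non-negative entries, so $Hx\ge e^{\pi|t|}x$. Thus the spectral radius of $H$ is at least $e^{\pi|t|}$. The length of $\gamma$ is twice its logarithm. ∎

Letting $t\to\infty$ and using (R2), we recover the inequality $i(\lambda,\gamma)\ge2\pi$ of Bonahon and Otal.

### 5.2. Compactness

We use the *Thurston metric* of $\operatorname{Gr}_\lambda m$, which is the infimum of the Poincaré metrics of all immersed round discs [KP, Du]. If $\lambda$ is a multicurve, it is the metric $m$ with flat cylinders inserted. It depends continuously on $(m,\lambda)$. Consequently, for all $\lambda$ its area is $2\pi|\chi|+\ell_m(\lambda)$, and every curve homotopic to $\gamma$ has length at least
$$\sqrt{\ell_m(\gamma)^2+i(\lambda,\gamma)^2}. \tag{5.3}$$

**Lemma 5.2.** *Let $\rho_n\in\mathcal{CC}$ have data $(m_n,\lambda_n)$ on $S_j$. Suppose that $t_n\to t$ and $X_n=E_{t_n\lambda_n}m_n\to X$. If every meridian on $S_j$ is longer than $2\pi|t|$ in $X$, then the surfaces $\operatorname{gr}_{\lambda_n}m_n$ stay in a compact set.*

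*Proof.* If $\lambda_n$ is bounded, so is $m_n=E_{-t_n\lambda_n}X_n$, and the claim follows. Suppose instead that $\lambda_n\to\infty$ along a subsequence. Then $\ell_{m_n}(\lambda_n)=\ell_{X_n}(\lambda_n)\to\infty$.

Let $\mathcal D_n$ be a component of the domain of discontinuity covering $S_j$, normalized to lie in $\mathbb C$. Suppose its Poincaré metric has injectivity radius at least $\delta$ everywhere. Then every universal covering map from the unit disc to $\mathcal D_n$ is injective on the disc of radius $\tanh(\delta/2)$ about $0$. By Koebe's quarter theorem, the Thurston metric is at most $4/\tanh(\delta/2)$ times the Poincaré metric. Comparing areas bounds $\ell_{m_n}(\lambda_n)$ in terms of $\delta$, as in [BC]. So the $\mathcal D_n$ contain essential loops whose Poincaré lengths tend to zero.

For large $n$, such a loop projects to a curve homotopic to a power of a short simple closed geodesic $\gamma_n$ of the conformal boundary. Since $\pi_1M$ is torsion free, $\gamma_n$ is a meridian. Its collar therefore lifts to an annulus in $\mathcal D_n$ whose modulus tends to infinity. After a Möbius transformation, this annulus contains an essential round annulus $\{1/R_n<|w|<R_n\}$ with $R_n\to\infty$.

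The round discs inscribed in the round annulus show that the unit circle has Thurston length at most $2\pi(R_n+1)/(R_n-1)$. By (5.3) and $i(\lambda_n,\gamma_n)\ge2\pi$ we conclude that
$$\ell_{m_n}(\gamma_n)\to0,\qquad i(\lambda_n,\gamma_n)\to2\pi .$$
By (R2), $\ell_{X_n}(\gamma_n)\le2\pi|t|+o(1)$. Since $X_n\to X$, only finitely many curves occur among the $\gamma_n$. One of them has length at most $2\pi|t|$ in $X$, a contradiction. ∎

### 5.3. Injectivity and the image

We pass to real parameters with a topological version of Hurwitz's theorem. Limits of homeomorphisms are used in a similar way in [DS1, DS2].

**Lemma 5.3.** *Let continuous injections $f_n:\mathcal{CC}\to\mathcal T$ converge locally uniformly to $f$. Suppose that $\rho$ is isolated in its fibre $f^{-1}(f(\rho))$. Then this fibre is $\{\rho\}$, and $f(\rho)$ lies in the image of $f_n$ for large $n$.*

*Proof.* Let $B$ be a closed ball about $\rho$ containing no other point of the fibre. Let $B'$ be an open ball about $f(\rho)$ whose closure misses $f(\partial B)$. For large $n$, the set $f_n(\partial B)$ misses $B'$, and $f_n(\rho)\in B'$. By invariance of domain $f_n(B)\cap B'$ is open and closed in $B'$, so $B'\subset f_n(B)$. A second point $\rho'$ of the fibre would satisfy $f_n(\rho')\in B'$ for large $n$, contradicting the injectivity of $f_n$. ∎

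*End of the proof of Theorem 4.1.* The map $\Phi_z$ is a locally uniform limit of the diffeomorphisms with parameters $z_j+i/n$. To prove injectivity, it suffices by Lemma 5.3 to find an isolated point in every non-empty fibre.

A non-Fuchsian point is isolated in its fibre, since $d\Phi_z$ is invertible there. Suppose a fibre contains only Fuchsian points. Their bending laminations range over a countable set. By (R3), $\lambda$ and $\Phi_z(\rho)$ determine $m$, and hence $\rho$. So the fibre is closed and countable, and it has an isolated point by Baire's theorem.

Thus $\Phi_z$ is injective, and it is open by invariance of domain. The length of a closed geodesic has no local minimum on Teichmüller space. So the inequality of Lemma 5.1 is strict on the open image, which therefore lies in $U_z$.

Finally let $X\in U_z$. For $0\le r\le1$ let $z(r)$ be obtained from $z$ by multiplying the real entries by $r$. Then $X\in U_{z(r)}$ for all $r$.

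Suppose that $r_n\to r$ and that $\Phi_{z(r_n)}(\rho_n)$ converges to a point of $U_{z(r)}$. Then the conformal boundaries of the $\rho_n$ stay in a compact set. This follows from Lemma 5.2 on the components with real parameter and from (2.4) on the others. By the Ahlfors–Bers theorem a subsequence of $\rho_n$ converges.

In particular, $\Phi_{z(0)}$ is a proper open map to $U_{z(0)}=\mathcal T$, so it is onto. Hence the set of $r$ for which $X$ lies in the image of $\Phi_{z(r)}$ contains $0$. This set is closed by the preceding paragraph and open by Lemma 5.3. So it contains $1$. ∎

## 6. Concluding remarks

**Relations to hyperbolic polyhedra.** Bücking asked for a family of polyhedra interpolating between the two known cases. By (2.2) one polyhedral surface suffices, and what varies with $\vartheta$ is the earthquake applied to its metric. Theorem 4.1 is the global form of her local rigidity statement in the setting of convex cores. For polyhedral surfaces we have treated only $\operatorname{Im}z>0$, and we have not considered manifolds with cusps.

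**Relations to holomorphic motions.** Take all $z_j$ equal. Theorems 3.1 and 4.1 say that the graphs of the holomorphic discs $z\mapsto\Phi_z(\cdot)$ are disjoint and fill the product of $\mathbb H$ with Teichmüller space. For convex cores these discs are bounded in a Bers embedding and continuous up to $\mathbb R$. Poisson's formula then gives
$$\Phi_i(\rho)=\frac1\pi\int_{-\pi/2}^{\pi/2}\Phi_{\tan\vartheta}(\rho)\,d\vartheta .$$
In these coordinates the conformal boundary is the average of the $\vartheta$-conformal structures.

**Relations to Kähler geometry.** For real $t$, equations (4.3) and (4.4) give $\Phi_t^*\omega=(1+t^2)\,\Phi_0^*\omega$. By (4.5) and Lemma 4.5 this is a continuous Kähler form on the non-Fuchsian part of $\mathcal{CC}$. It is the analogue for convex cores of the Kähler form of David and Eynard [DE]. That it depends on $t$ only through a constant factor corresponds to Bücking's observation that her functionals have the same Hessian for all $\vartheta$.
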